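# Rayleigh–Bénard convection without sources generates all finite dimensional dynamics on globally attracting manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three dimensional Boussinesq equations in a rigid vessel whose bottom and top are held at two constant temperatures and whose other walls are insulated. There are no heat sources and no force except uniform gravity. We prove that the shape of the vessel can produce any finite dimensional dissipative dynamics, up to an arbitrarily small $C^r$ error, on an invariant manifold that attracts every weak solution. The dependence on the Rayleigh number can be prescribed as well, and the Prandtl number is arbitrary. In particular, there are vessels with a Lorenz attractor, and vessels in which almost every regular solution converges to a single hyperbolic strange attractor and obeys its statistics.

## 1. Introduction

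This paper concerns a viscous fluid that is heated from below and driven in no other way. Lorenz [12] found chaos in a three-mode truncation of this problem. Ruelle and Takens [18] proposed that turbulence is motion on a strange attractor of the full equations. In its complete form, the proposal says that typical initial data converge to such an attractor and share the same statistics [17]. We prove this for convection in suitable vessels.

It follows from a more general result. Take any family of vector fields on a ball that point inward at the boundary and depend on one parameter. Then there is a polyhedral vessel in which every weak solution of the Boussinesq equations eventually follows an arbitrarily small perturbation of this family. The parameter is the Rayleigh number.

The realization of vector fields by parabolic equations goes back to Poláčik [15]; Dancer and Poláčik [5] included the domain among the parameters. Vakulenko applied the method to fluids. He obtained all hyperbolic dynamics for Marangoni convection by adjusting the Prandtl number and a distributed heat source [25]. He then did the same for the Boussinesq equations, adjusting the viscosity, a heat source and a spatial perturbation of gravity [26]. In these theorems the dynamics is written into artificial terms of the equations. Moreover, as noted in [25], the invariant manifolds attract only nearby solutions.

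Torres de Lizaur [22] embedded chaotic flows in the Euler equations on manifolds of high dimension. Cadiot [4] recently gave a computer-assisted proof of a transverse homoclinic orbit for the Navier–Stokes equations with Kolmogorov forcing. This yields a horseshoe, which does not determine the behaviour of typical solutions. For convection without sources, the Lorenz equations are known to govern a one dimensional model of a heated loop [27]. We know of no earlier proof of a strange attractor for the full convection equations without sources.

Our vessel consists of narrow vertical chambers joined by long horizontal capillaries. In the limit it becomes a network of well mixed boxes, like Stommel's model of ocean circulation [20]. Morita and Jimbo [13] used domains with thin channels to reduce reaction–diffusion systems to ordinary differential equations. Here there are three difficulties.

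First, the network must be programmable. A small chamber between a hot and a cold reservoir has a temperature that is a logistic function of the flux through it. This flux is an affine function of the other temperatures, with weights set by the heights of the capillaries. We thus obtain a neural network, and can use the approximation ideas of [7, 11, 24].

Second, we must control all weak solutions. Thinness gives eventual regularity, in the spirit of [16]. We choose the proportions of the vessel so that the maximum principle also makes the fast variables globally stable.

Third, advection in the capillaries is as strong as diffusion, so it is not a small perturbation of a linear problem. We take the time derivative of the fast variables as the unknown. It satisfies a quasilinear equation for which energy estimates suffice.

Sections 2 and 3 state the problem and the results. Section 4 contains an abstract invariant manifold lemma. Section 5 constructs the vessel, Section 6 estimates weak solutions, and Section 7 reduces the equations to the network. Section 8 programs the network, and Section 9 completes the proofs.

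The letters $c,C,C_j$ denote positive constants that may change from line to line. They do not depend on the parameters $L$ and $\eta$ introduced below, or on the Prandtl number $\Pr\ge\Pr_0$.

## 2. Rayleigh–Bénard problem in a vessel

A *vessel* is a bounded connected Lipschitz polyhedral domain $\Omega\subset\mathbf R^2\times(0,1)$ with faces in both planes $z=0$ and $z=1$. The unions of these faces are $\Gamma_0$ and $\Gamma_1$. The velocity $u$, pressure $P$ and temperature $\theta$ satisfy

$$
{\Pr}^{-1}(u_t+u\cdot\nabla u)=\Delta u-\nabla P+\mathrm{Ra}\,\theta e_3,\qquad \nabla\cdot u=0,\qquad \theta_t+u\cdot\nabla\theta=\Delta\theta, \tag{2.1}
$$

$$
u|_{\partial\Omega}=0,\qquad \theta|_{\Gamma_0}=1,\qquad \theta|_{\Gamma_1}=0,\qquad \partial_\nu\theta=0\ \text{ on the rest of }\partial\Omega. \tag{2.2}
$$

Let $V$ be the space of divergence free fields in $H^1_0(\Omega)^3$. Let $E$ be the space of functions in $H^1(\Omega)$ vanishing on $\Gamma_0\cup\Gamma_1$.

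A *weak solution* is a pair defined for $t\ge0$ with $u\in L^\infty_tL^2\cap L^2_tV$ and $\theta\in L^\infty_{t,x}\cap L^2_tH^1$ on bounded time intervals. It takes the prescribed values on $\Gamma_0,\Gamma_1$ and satisfies (2.1) tested against $V$ and $E$. The velocity satisfies the Leray–Hopf energy inequality starting from almost every time. Such solutions exist for all divergence free $u_0\in L^2$ tangent to the boundary and all $\theta_0\in L^\infty$. We do not assume uniqueness.

Let $\theta_c$ be the harmonic function satisfying (2.2), and put $\mathcal H=V\times(\theta_c+E)$. Let $\mathbf A$ be the positive self-adjoint operator formed by the Stokes operator and the Laplacian. Interpolation gives $D(\mathbf A^{1/4})\subset L^3$. Hence the remaining terms of (2.1) define a continuous polynomial map from $D(\mathbf A^{1/2})=V\times E$ to $D(\mathbf A^{-1/4})$. By [10, §§3.3–3.4], the problem defines a local semiflow on $\mathcal H$, jointly smooth in time and data for $t>0$. Its trajectories are the *strong solutions*.

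Let $\mathcal X=\{(u,\theta)\in\mathcal H:\theta\in C(\overline\Omega)\}$, with the sum of the $H^1$ norm and the uniform norm of $\theta$. Let $\mathcal R\subset\mathcal X$ be the set of data whose strong solution is global. By the maximum principle, these solutions are weak solutions.

## 3. Main result

Let $\mathcal B^n$ be the closed unit ball in $\mathbf R^n$. A vector field $Q$ on $\mathcal B^n$ is *inward* if $x\cdot Q(x)<0$ for $|x|=1$.

**Definition 3.1 (global realization).** Problem (2.1), (2.2) *globally realizes* an inward $C^r$ field $\tilde Q$ if there are a $C^r$ embedding $Z:\mathcal B^n\to\mathcal H$ and a number $t_*>0$ with the following properties.

(i) If $dx/d\tau=\tilde Q(x)$, then $Z(x(t/t_*))$ is a strong solution.

(ii) For every weak solution there is a trajectory $x(\tau)$ of $\tilde Q$, defined for large $\tau$, such that
$$\|(u,\theta)(t)-Z(x(t/t_*))\|_{H^1}=O(e^{-t/t_*}),\qquad t\to\infty .$$

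Thus $\mathcal M=Z(\mathcal B^n)$ is an inertial manifold, and $\tilde Q$ describes the entire long time behaviour of the fluid.

**Theorem 3.2.** *Let $n\ge1$, $r\ge2$, $\delta>0$ and $\Pr_0>0$. Let $Q\in C^r(\mathcal B^n\times[1,2];\mathbf R^n)$ be a family of inward fields. Then there are a vessel $\Omega$ and a number $\mathrm{Ra}_0$ with the following property. For every $\Pr\ge\Pr_0$ there is an inward family $\tilde Q$ with*
$$\|\tilde Q-Q\|_{C^r(\mathcal B^n\times[1,2])}<\delta$$
*such that, for each $\rho\in[1,2]$, the problem with $\mathrm{Ra}=\rho\,\mathrm{Ra}_0$ globally realizes $\tilde Q(\cdot,\rho)$.*

Global attraction allows us to describe typical solutions.

**Theorem 3.3.** *For every $\Pr_0>0$ there are $\Omega$ and $\mathrm{Ra}_0$ such that the following holds for all $\Pr\ge\Pr_0$ and $\mathrm{Ra}\in[\mathrm{Ra}_0,2\mathrm{Ra}_0]$. The set $\mathcal R$ is open in $\mathcal X$ and contains all data with $u_0=0$ and $|\theta_0|\le2$. There is a compact invariant set $\mathfrak A\subset\mathcal H$, orbitally equivalent to the suspended Plykin attractor, with an ergodic measure $\mathfrak m$ of positive entropy, such that:*

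*(i) the solutions starting in an open dense subset of $\mathcal R$ converge to $\mathfrak A$;*

*(ii) for every nondegenerate Gaussian measure on $\mathcal X$, almost every solution starting in $\mathcal R$ converges to $\mathfrak A$ and satisfies*
$$\lim_{T\to\infty}\frac1T\int_0^T\Phi(u(t),\theta(t))\,dt=\int\Phi\,d\mathfrak m\qquad\text{for all }\Phi\in C(\mathcal H);$$

*(iii) every steady or periodic solution is unstable.*

**Corollary 3.4.** *For every Prandtl number, each of the following occurs in some vessel:*

*(a) any given compact hyperbolic set of a $C^1$ vector field on a closed manifold, up to orbital equivalence;*

*(b) a Lorenz attractor, inside a globally realized small perturbation of the Lorenz system with parameters $10,\,28,\,8/3$;*

*(c) as $\mathrm{Ra}$ increases, any given bifurcation scenario of an inward family that is stable under $C^r$ small perturbations of the family.*

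## 4. Invariant manifolds for quasilinear slow–fast systems

Let $Y\subset H\subset Y^*$ be a Gelfand triple of separable Hilbert spaces with compact embeddings. Denote the norms of $Y$ and $H$ by $\|\cdot\|$ and $|\cdot|$, and assume $|y|\le C_0\|y\|$. Consider

$$
X'=f(X,p),\qquad \eta p'+B(X,p)p=\eta\,G(X,p). \tag{4.1}
$$

Here $f,G,B$ are smooth maps from $\mathbf R^N\times H$ to $\mathbf R^N$, $Y^*$ and $\mathcal L(Y,Y^*)$. We assume that their derivatives of each order $k\ge0$ are bounded by $C_k$, and that $\langle By,y\rangle\ge\frac12\|y\|^2$. Solutions are taken with $p\in L^2_{loc}Y\cap H^1_{loc}Y^*\subset C_\tau H$.

**Lemma 4.1.** *Let $r\ge2$ and $0<\delta<1$. There is $\eta_0$, depending only on $N,r,\delta$ and the $C_k$, such that for $0<\eta<\eta_0$ system (4.1) defines a semiflow $S_\tau$ on $\mathbf R^N\times H$ with*
$$|p(\tau)|\le|p(0)|e^{-c\tau/\eta}+C\eta. \tag{4.2}$$
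*It has a positively invariant graph $p=W(X)$ with $\|W\|_{C^r}<\delta$. There is a $C^1$ map $\Pi:\{|p|<1\}\to\mathbf R^N$ with $\Pi(X,W(X))=X$ such that, for $\hat X=\Pi(X,p)$,*
$$|S_\tau(X,p)-S_\tau(\hat X,W(\hat X))|\le Ce^{-\tau}.$$

**Proof.** *Step 1: uniform smoothness.* Testing with $p$ gives
$$\eta\tfrac{d}{d\tau}|p|^2+\tfrac12\|p\|^2\le C\eta^2 .$$
This yields (4.2), and $\eta^{-1}\int_0^1\|p\|^2\le C$ if $|p(0)|\le3$. Galerkin's method and the Aubin–Lions lemma give existence. The linearized system with sources is
$$\chi'=Df\cdot(\chi,\pi)+f_1,\qquad \eta\pi'+B\pi=-(DB\cdot(\chi,\pi))p+\eta\,DG\cdot(\chi,\pi)+G_1 .$$
For $\mathcal E=|\chi|^2+|\pi|^2$ it gives
$$\mathcal E'+\frac{\|\pi\|^2}{2\eta}\le C\Big(1+\frac{\|p\|^2}{\eta}\Big)\mathcal E+C|f_1|^2+\frac C\eta\|G_1\|_{Y^*}^2. \tag{4.3}$$
Hence the linearized problem is uniquely solvable. The difference of two solutions obeys (4.3) without sources, which gives uniqueness. The implicit function theorem gives smooth dependence on the data.

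Each derivative of the solution with respect to the data solves the linearized system, with sources formed from lower derivatives. Every term of $G_1$ either has a factor $\eta$, or is a derivative of $B$ applied to $p$ or to one lower derivative of $p$. Only this last factor is measured in $Y$. By induction and (4.3), the quantity $\sup_{[0,1]}\mathcal E+\eta^{-1}\int_0^1\|\pi\|^2$ is bounded for each derivative, uniformly in $\eta$ and $|p(0)|\le3$.

Let $\Phi$ be the time one map of $f(\cdot,0)$, and write $S=S_1=(S^X,S^p)$. By (4.2), $S(X,p)-(\Phi(X),0)=O(\eta)$ for $|p|\le3$. Interpolation along segments shows that
$$\alpha:=\|S-(\Phi,0)\|_{C^{r+1}(\{|p|\le2\})}\to0\qquad(\eta\to0).$$

*Step 2: graph transform.* Let $\|W\|_{C^{r+1}}\le1$. The map $\Psi_W=S^X(\cdot,W(\cdot))$ is $C\alpha$-close to $\Phi$ in $C^{r+1}$. So it is a diffeomorphism whose inverse has bounded derivatives. The map
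$$\mathcal GW=S^p(\cdot,W(\cdot))\circ\Psi_W^{-1}$$
has $C^{r+1}$ norm at most $C\alpha\le1$. Since $\|D_pS\|\le\alpha$, the point $(X_1,p_1)=S(X,p)$ satisfies
$$|p_1-\mathcal GW(X_1)|\le2\alpha|p-W(X)|. \tag{4.4}$$
Thus $\mathcal G$ contracts the uniform norm. Its iterates converge uniformly, and by interpolation in $C^r$, to a fixed point $W$ with $\|W\|_{C^r}\le C\alpha$.

By (4.4), the graph of $W$ consists exactly of the points that have a backward $S$-orbit in $\{|p|\le2\}$. By (4.2), $S_\tau$ maps a backward orbit in the graph to such an orbit. Hence the graph is positively invariant.

*Step 3: asymptotic phase.* Put $\Psi=\Psi_W$, $(X_k,p_k)=S^k(X,p)$ and $\Pi_k=\Psi^{-k}(X_k)$. By (4.4), $|X_{k+1}-\Psi(X_k)|\le C(2\alpha)^k$. Hence there is $K$, independent of $\eta$, such that $|\Pi_{k+1}-\Pi_k|\le C(K\alpha)^k$ and the first two derivatives of $\Pi_k$ are at most $CK^k$. For small $\alpha$, interpolation shows that $\Pi_k$ converges in $C^1$ on $\{|p|\le1\}$. The limit satisfies $|X_k-\Psi^k(\Pi)|\le C(2\alpha)^k$. Step 1 extends this estimate to noninteger times. ∎

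## 5. Construction of the vessel and auxiliary estimates

### 5.1. Networks

A *network* is a finite connected graph without loops, in which multiple edges are allowed. Its vertices are *tanks* $1,\dots,n$, *mixers*, *hot* vertices and *cold* vertices. There is at least one hot and one cold vertex.

An edge $e$, oriented from $e^-$ to $e^+$, has a thermal conductance $c_e>0$, a hydraulic conductance $k_e\ge0$ and a height $h_e\in(-\frac14,\frac14)$. We require that $h_e=0$ whenever $e$ meets a mixer, and that the edges with $k_e>0$ connect all vertices.

The temperature $T_i$ equals $X_i$ at tank $i$, $1$ at hot vertices and $0$ at cold vertices. The fluxes $q_e$ are determined by Kirchhoff's laws, with unknown pressures $P_i$:

$$
q_e=k_e\big(P_{e^-}-P_{e^+}+\rho h_e(T_{e^-}-T_{e^+})\big),\qquad \sum_{e\ni i}q_{i,e}=0. \tag{5.1}
$$

Here $q_{i,e}=\pm q_e$ is the flux out of $i$ along $e$. The fluxes do not depend on the temperatures of the mixers. Put $\beta(s)=s/(e^s-1)$ and

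$$
F_i=\sum_{e\ni i}c_e\,\beta(q_{i,e}/c_e)\,(T_{j(i,e)}-T_i), \tag{5.2}
$$

where $j(i,e)$ is the other end of $e$. The temperatures of the mixers are defined by the equations $F_i=0$ at the mixers. Since $\beta>0$, the discrete maximum principle shows that they have a unique solution.

The *network field* is $F(X,\rho)=(F_1,\dots,F_n)$. It depends smoothly on $X$, $\rho$ and the conductances.

Let $J$ be the integral of the solution of $-\Delta\phi=1$ in the unit square with zero boundary values. A network is *buildable* if there are a number $R>0$ and distinct points $o_i\in\mathbf R^2$, no three collinear, such that

$$
k_e=RJ\,l_ec_e^2,\qquad l_e=|o_{e^+}-o_{e^-}|. \tag{5.3}
$$

Until the end of Section 7 we fix a buildable network. Constants may depend on it.

### 5.2. The vessel

Let $L$ be large and put
$$\varepsilon=e^{-L},\qquad w=L^2\varepsilon,\qquad \kappa=\varepsilon^2/L,\qquad \mathrm{Ra}_0=R\varepsilon^{-2},\qquad t_*=w^2/\kappa=L^5 .$$

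Choose a convex polygon $D$ of area $2$, circumscribed about a circle centred at $0$, that has all the directions $\pm(o_{e^+}-o_{e^-})$ among its outer normals. Vertex $i$ becomes the *chamber* $K_i=(Lo_i+wD)\times I_i$, where $I_i$ is

- $(\frac14,\frac34)$ for a tank;
- $(0,\frac34)$ for a hot vertex;
- $(\frac14,1)$ for a cold vertex;
- $(\frac12-w,\frac12+w)$ for a mixer.

Each tank has volume $w^2$.

Edge $e$ becomes a horizontal *tube* $\mathcal T_e$ with square section of side $r_e\varepsilon$, where $r_e^2=c_el_e$. Its axis lies over the segment from $Lo_{e^-}$ to $Lo_{e^+}$, at a height $z_e=\frac12+h_e+O(\varepsilon)$. The shifts $O(\varepsilon)$ are chosen so that the tubes have disjoint closures. Each tube has length $l_eL-O(w)$ and meets its two chambers perpendicularly, in square *mouths* interior to faces.

The vessel $\Omega$ is the union of the chambers, tubes and mouths.

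### 5.3. Function spaces and estimates

We write $\|\cdot\|_k$ for the norm of $L^k(\Omega)$. Let $\tilde E$ be the space of $H^1$ functions that vanish on $\Gamma_1$ and are constant on $\Gamma_0$. Define

$$
a(\theta,\varphi)=\frac1\kappa\int\nabla\theta\cdot\nabla\varphi,\qquad m(\theta,\varphi)=\frac1{w^2}\int\theta\varphi,
$$
$$
d(v,\theta,\varphi)=\frac1\kappa\int(v\cdot\nabla\theta)\varphi,\qquad g(\theta,v)=\frac1\kappa\int\theta v_3,
$$
$$
a_1(u,v)=L\int\nabla u:\nabla v,\qquad m_1(u,v)=\frac1{L^4\Pr}\int u\cdot v,\qquad b(u,\tilde u,v)=\frac L{\Pr}\int(u\cdot\nabla\tilde u)\cdot v .
$$

The forms $d$ and $b$ are antisymmetric in their last two arguments. We use the norms $\|\theta\|^2=a(\theta,\theta)$ on $\tilde E$ and $\|v\|^2=a_1(v,v)$ on $V$.

For a large fixed $C$, the vessel fills at most half of any cube of side $Cw$. Extending $v\in V$ by zero, we obtain from the Poincaré and Sobolev inequalities

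$$
\|v\|_2\le Cw\|\nabla v\|_2,\qquad \|v\|_3\le Cw^{1/2}\|\nabla v\|_2,\qquad \|v\|_{L^2(\mathcal T_e)}\le C\varepsilon\|\nabla v\|_2 . \tag{5.4}
$$

Let $\kappa q_e(v)$ be the flux of $v$ through $\mathcal T_e$. Then

$$
\begin{gathered}
m_1(v,v)\le Cw^2\|v\|^2,\qquad |b(u,\tilde u,v)|\le Cw^{1/2}\|u\|\|\tilde u\|\|v\|,\\
|q_e(v)|\le C(\kappa L)^{-1}\|v\|_{L^1(\mathcal T_e)}\le C\|v\|.
\end{gathered} \tag{5.5}
$$

A *graph function* is a continuous function on the graph that is $H^1$ on each edge, the edges being parametrized by $[0,1]$. We identify it with a function on $\Omega$ that is constant on chambers and on cross-sections of tubes. We use graph functions $\psi_0,\dots,\psi_n$ that are affine on edges. The function $\psi_0$ equals $1$ at the hot vertices, and $\psi_i$ equals $1$ at tank $i$. All their other vertex values are $0$.

For $\theta\in\tilde E$, let $\bar\theta$ be its average over horizontal sections in chambers and over cross-sections in tubes. Let $T_i(\theta)$ be its mean over $K_i$ for tanks and mixers, and its value on $\Gamma_0$ or $\Gamma_1$ for hot or cold vertices. Let $\theta^\flat$ be the graph function with vertex values $T_i(\theta)$ that differs from $\bar\theta$ by an affine function on each edge.

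**Lemma 5.1.** *For $\theta\in\tilde E$,*
$$\|\theta-\bar\theta\|_2\le Cw\|\nabla\theta\|_2,\qquad \|\theta-\bar\theta\|_6\le C\|\nabla\theta\|_2, \tag{5.6}$$
$$\|\bar\theta-\theta^\flat\|_\infty\le Cw^{-1}\|\nabla\theta\|_2=CL^{-5/2}\|\theta\|,\qquad \|\theta^\flat\|+\|\theta^\flat\|_\infty\le C\|\theta\|. \tag{5.7}$$

**Proof.** Cut each chamber and tube into blocks whose length is comparable to their width. The scaled Poincaré and Sobolev inequalities on the blocks sum to (5.6).

In a chamber, $\int|\bar\theta_z|^2dz\le Cw^{-2}\|\nabla\theta\|_2^2$, which bounds $\bar\theta-T_i$. Now consider a mouth and the cube inside the chamber that has this mouth as a face. The means of $\theta$ over the mouth and over the cube differ by at most $C\varepsilon^{-1/2}\|\nabla\theta\|_2$. By (5.6), the same bound holds for the mean of $\theta-\bar\theta$ over the cube. Since $\varepsilon^{-1/2}\le w^{-1}$, this bounds the affine corrections and proves the first part of (5.7).

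Averaging does not increase the Dirichlet integral in a tube, so $\|\theta^\flat\|\le C\|\theta\|$. The uniform bound follows because the graph is connected and $\theta^\flat$ vanishes at a cold vertex. ∎

**Lemma 5.2.** *For $v\in V$ and $\theta,\varphi\in\tilde E$,*
$$d(v,\theta,\varphi)=\sum_eq_e(v)\int_0^1(\theta^\flat)'\varphi^\flat\,ds+O(L^{-1/2})\|v\|\|\theta\|\|\varphi\|, \tag{5.8}$$
$$g(\theta,v)=\sum_eh_e\big(T_{e^-}(\theta)-T_{e^+}(\theta)\big)q_e(v)+O(L^{-5/2})\|\theta\|\|v\|. \tag{5.9}$$
*In particular, $d$ and $g$ are bounded uniformly in $L$. If $\theta$ is bounded, then*
$$
\begin{gathered}
|d(v,\theta,\varphi)|\le CL^2\|\theta\|_\infty\|v\|\|\varphi\|,\\
|a(\theta,\psi_i)|+|d(v,\theta,\psi_i)|\le C\|\theta\|_\infty(1+\|v\|).
\end{gathered} \tag{5.10}
$$

**Proof.** The sum in (5.8) equals $d(v,\theta^\flat,\varphi^\flat)$. The remainder is
$$d(v,\theta,\varphi-\varphi^\flat)-d(v,\varphi^\flat,\theta-\theta^\flat).$$
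By (5.4) and Lemma 5.1,
$$\|v(\varphi-\varphi^\flat)\|_2\le\|v\|_3\|\varphi-\bar\varphi\|_6+\|v\|_2\|\bar\varphi-\varphi^\flat\|_\infty\le C\|\nabla v\|_2\|\nabla\varphi\|_2 .$$
The same holds for $\theta$. Since $\|\nabla v\|_2=L^{-1/2}\|v\|$, we obtain (5.8).

For (5.9), let $\|\theta\|=\|v\|=1$. Replacing $\theta$ by $\bar\theta$ changes $g$ by $O(w^2/\varepsilon)$. The trace inequality and (5.4) show that the integral of $|v|$ over a mouth is at most $C\varepsilon^{3/2}\|\nabla v\|_2$. In a tube,
$$\bar\theta v_3=\nabla\cdot\big((z-z_e)\bar\theta v\big)-(z-z_e)\,v\cdot\nabla\bar\theta ,$$
so the tube contributes $O((\varepsilon L)^{1/2})$ to $g$.

In $K_i$ we have $\bar\theta v_3=\nabla\cdot(\Theta_iv)$, where $\Theta_i(z)=\int_{1/2}^z\bar\theta$. On the mouth of $e$, $\Theta_i=\Theta_i(\frac12+h_e)+O(\varepsilon)$, and the last term again contributes $O((\varepsilon L)^{1/2})$. By (5.7), $\Theta_i(\frac12+h_e)=h_eT_i+O(L^{-5/2})$. Summing over the mouths gives (5.9).

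Finally,
$$|d(v,\theta,\varphi)|=|d(v,\varphi,\theta)|\le\kappa^{-1}\|\theta\|_\infty\|v\|_2\|\nabla\varphi\|_2 .$$
This gives the first bound in (5.10), because $w/\varepsilon=L^2$. The gradient of $\psi_i$ vanishes in the chambers and is an axial constant of size $O(1/L)$ in each tube. So $a(\theta,\psi_i)$ involves only the values of $\bar\theta$ at the ends of the tubes, and $d(v,\psi_i,\theta)$ is bounded by (5.5). ∎

Let $\mathcal Z$ be the space of flux vectors with zero net flux at every vertex. Then $q(v)\in\mathcal Z$ for all $v\in V$.

**Lemma 5.3.** *For $q\in\mathcal Z$,*
$$\min\{\|v\|^2:\ v\in V,\ q(v)=q\}\to R\sum_eq_e^2/k_e\qquad(L\to\infty).$$

**Proof.** If $\phi$ vanishes on the boundary of a square of side $s$, then $(\int\phi)^2\le Js^4\int|\nabla\phi|^2$, with equality for the Poiseuille profile. Apply this to the axial velocity in each cross-section. The resulting lower bound tends to $\sum l_eq_e^2/(Jr_e^4)$, which equals $R\sum q_e^2/k_e$ by (5.3).

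For the upper bound, take Poiseuille flows in the tubes. Prolong them a distance $\varepsilon$ into the chambers with a linear cutoff. This gives $v^0\in H^1_0$ of size $O(1/L)$, with $\|\nabla v^0\|^2_{L^2(K_i)}\le C\varepsilon L^{-2}$. In each chamber, $\nabla\cdot v^0$ has mean zero and $L^1$ norm $O(\kappa)$.

Cover the chamber by a chain of $O(1/w)$ blocks of height $2w$, with bounded multiplicity and with consecutive overlaps of height at least $w$. Passing partial sums of the integral through the overlaps, write $\nabla\cdot v^0=\sum f_j$. Here $f_j$ has mean zero and is supported in block $j$, and
$$\sum\|f_j\|_2^2\le C(\varepsilon L^{-2}+\kappa^2w^{-4})\le CL^{-2}.$$
By Bogovskii's theorem [9, §III.3], $f_j=\nabla\cdot v_j$ with $v_j\in H^1_0$ of the block and $\|\nabla v_j\|_2\le C\|f_j\|_2$. The constant is scale invariant. The field $v^0-\sum v_j$ belongs to $V$ and has fluxes $q$. The chambers contribute only $O(1/L)$ to its squared norm. ∎

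### 5.4. Evolution equations

The slow variables are $X_i(\theta)=m(\theta,\psi_i)$, $1\le i\le n$. The tubes and mixers have total volume $O(L^{-3}w^2)$. Hence
$$X_i(\theta)=T_i(\theta)+O(L^{-3})\|\theta\|. \tag{5.11}$$

Let $E_0=\{\varphi\in E:X(\varphi)=0\}$. For $\varphi\in E_0$ we have $T_i(\varphi)=O(L^{-3})\|\varphi\|$ at all vertices except the mixers, and the edges at mixers have $h_e=0$. Lemmas 5.1 and 5.2 therefore give
$$m(\varphi,\varphi)\le CL^{-3}\|\varphi\|^2,\qquad |g(\varphi,v)|\le CL^{-5/2}\|\varphi\|\|v\|\qquad(\varphi\in E_0). \tag{5.12}$$

Let $\theta_X$ be the element of $\psi_0+\operatorname{span}(\psi_1,\dots,\psi_n)$ with slow variables $X$. Write $\theta=\theta_X+\xi$ with $\xi\in E_0$, and put $y=(\xi,u)\in Y=E_0\times V$. In the time $\tau=t/t_*$, the problem with $\mathrm{Ra}=\rho\,\mathrm{Ra}_0$ is equivalent to

$$X_i'=-a(\theta,\psi_i)-d(u,\theta,\psi_i), \tag{5.13}$$
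$$m(\xi',\varphi)+a(\theta,\varphi)+d(u,\theta,\varphi)=0\qquad(\varphi\in E_0), \tag{5.14}$$
$$m_1(u',v)+a_1(u,v)+b(u,u,v)=\rho R\,g(\theta,v)\qquad(v\in V). \tag{5.15}$$

## 6. Large time estimates for weak solutions

The velocity acts on $\xi$ with strength at most $L^2$, by (5.10). In turn, $\xi$ acts on the velocity with strength $L^{-5/2}$, by (5.12). The product is small, and this makes the fast variables stable.

**Proposition 6.1.** *Let $L$ be large and $\rho\in[1,2]$. After a finite time, every weak solution has $y\in H^1_{loc}Y$ and satisfies*
$$X\in[-3,3]^n,\qquad \|y\|\le R_0,\qquad m(\xi',\xi')+L^4m_1(u',u')\le CL,$$
*where $R_0$ and $C$ are independent of $L$ and of the solution.*

**Proof.** *Step 1: temperature.* Let $\phi$ be $(\theta-1)_+$ or $(-\theta)_+$, so that $\phi\in E$. When the heat equation is tested with powers of $\phi$, the advection term vanishes. Hence $\|\phi\|_\infty$ does not increase and $\|\phi\|_2$ decays exponentially. Moser's iteration gives $\|\phi(t+1)\|_\infty\le C(\Omega)\|\phi(t)\|_2$, exactly as without advection. Thus $|\theta|\le2$ after a time depending only on $\Omega$ and $\|\theta_0\|_\infty$. From then on $X\in[-3,3]^n$.

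*Step 2: regularity.* The force now satisfies $w\|\mathrm{Ra}\,\theta\|_2\le Cw^2\varepsilon^{-2}=CL^4$. By the energy inequality and (5.4), there is a later time $t_1$, from which the energy inequality holds, with $\|\nabla u(t_1)\|_2\le CL^4$.

The Stokes operator satisfies $A\ge cw^{-2}$. Therefore
$$\int_0^\infty\|A^{1/2}e^{-sA}\|\,ds\le Cw,\qquad \int_0^\infty\|A^{3/4}e^{-sA}\|\,ds\le Cw^{1/2}.$$
Also, $u\cdot\nabla v$ has norm at most $C\|\nabla u\|_2\|\nabla v\|_2$ in $D(A^{-1/4})$, with an absolute constant. Write Duhamel's formula in the time $s=\Pr\cdot t$. Since $w^{1/2}L^4/\Pr\to0$, it defines a contraction on a ball $\sup\|\nabla u\|_2\le CL^4$ in $C([t_1,\infty);V)$.

Serrin's theorem says that a weak solution with the energy inequality coincides with any solution in $L^4_tL^6$ having the same data and force [19, §V.1.5]. So the fixed point is $u$, and
$$U:=1+\limsup_{\tau\to\infty}\|u\|\le CL^{9/2}. \tag{6.1}$$

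*Step 3: time derivatives.* After some time $\tau_2$ we have $\|u\|\le2U$, and $|X'|\le CU$ by (5.10). Let a dot denote the difference quotient in $\tau$ with a fixed positive step. Then $\|\dot\theta_X\|\le CU$. Take difference quotients in (5.14) and (5.15), and test with $\dot\xi$ and $\dot u$. Antisymmetry, (5.5), (5.10) and (5.12) give
$$\tfrac12\tfrac d{d\tau}m(\dot\xi,\dot\xi)+\|\dot\xi\|^2\le C\big(U^2+L^2\|\dot u\|\big)\|\dot\xi\|,$$
$$\tfrac12\tfrac d{d\tau}m_1(\dot u,\dot u)+(1-Cw^{1/2}U)\|\dot u\|^2\le C\big(U+L^{-5/2}\|\dot\xi\|\big)\|\dot u\| .$$
For a large constant $C_1$, put
$$\mathcal E=m(\dot\xi,\dot\xi)+C_1L^4m_1(\dot u,\dot u),\qquad \mathcal D=\|\dot\xi\|^2+C_1L^4\|\dot u\|^2 .$$
Since $L^4\cdot L^{-5}\to0$, Young's inequality gives
$$\mathcal E'+\tfrac12\mathcal D\le C(U^4+L^4U^2),\qquad \mathcal E\le CL^{-3}\mathcal D. \tag{6.2}$$

We need an initial bound independent of the step. Embed $Y$ in $Y^*$ by means of $m$ and $m_1$. The equations show that $y'\in L^2_{loc}Y^*$, so $\dot y$ is bounded in this space. Moreover, $\mathcal E\le K\mathcal D^{1/2}\|\dot y\|_{Y^*}$ with $K$ independent of the step. Multiply (6.2) by $(\tau-\tau_2)^2$ and use
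$$2(\tau-\tau_2)\mathcal E\le\tfrac14(\tau-\tau_2)^2\mathcal D+4K^2\|\dot y\|^2_{Y^*}.$$
This bounds $\mathcal E(\tau_2+1)$ independently of the step.

Now integrate (6.2) and let the step tend to zero. We obtain $y\in H^1_{loc}Y$ and, for almost all large $\tau$,
$$m(\xi',\xi')+L^4m_1(u',u')\le CL^{-3}(U^2+L^2U)^2. \tag{6.3}$$

*Step 4: removing the dependence on $L$.* Test (5.14) with $\xi$ and use $d(u,\xi,\xi)=0$. By (5.12), (6.1) and (6.3),
$$\|\xi\|\le C(U+L^{-3}U^2)\le CL^{3/2}U. \tag{6.4}$$
Test (5.15) with $u$. By (5.5), the term $m_1(u',u)$ is at most $w\|u\|$ times a power of $L$. Hence
$$\|u\|\le C+CL^{-5/2}\|\xi\|\le C+CU/L .$$
Taking the upper limit gives $U\le C$. The proposition follows from (6.3) and the first inequality in (6.4). ∎

## 7. Finite dimensional invariant manifold

Let $\Lambda\ge1$ be a constant, chosen below. For $\theta=\theta_X+\xi$, define $\mathcal A(X,\rho,y)\in Y^*$ by
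$$\langle\mathcal A,(\varphi,v)\rangle=a(\theta,\varphi)+d(u,\theta,\varphi)+\Lambda\big[a_1(u,v)+b(u,u,v)-\rho Rg(\theta,v)\big].$$
This is a quadratic polynomial whose coefficients are bounded uniformly in $L$. Put $\eta=L^{-3}$, and let $H$ be the completion of $Y$ in the norm
$$|y|^2=\eta^{-1}\big(m(\xi,\xi)+\Lambda m_1(u,u)\big).$$
The embedding $Y\subset H$ is compact, and $|y|\le C\|y\|$ by (5.5) and (5.12). Equations (5.14) and (5.15) become
$$\eta y'+\mathcal A(X,\rho,y)=0. \tag{7.1}$$
Let $\mathcal K=[-5,5]^n\times[0,3]$.

**Lemma 7.1.** *There are $R_1>R_0$ and $\Lambda$ such that the following holds for large $L$. If $(X,\rho)\in\mathcal K$ and $\|p\|_{Y^*}\le1$, then the equation $\mathcal A(X,\rho,y)=-p$ has exactly one solution $y=\mathcal Y(X,\rho,p)$ with $\|y\|\le R_1$. It satisfies $\|y\|\le R_1/2$ and*
$$\langle D_y\mathcal A\,\tilde y,\tilde y\rangle\ge\tfrac12\|\tilde y\|^2\qquad(\tilde y\in Y).$$
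*Each derivative of $\mathcal Y$ is bounded uniformly in $L$.*

**Proof.** Write $p=(p_1,p_2)$. Given $(\xi,u)$, define first $\hat u$ and then $\hat\xi$ by the Lax–Milgram lemma:
$$a_1(\hat u,v)=\rho Rg(\theta_X+\xi,v)-b(u,u,v)-\Lambda^{-1}\langle p_2,v\rangle,$$
$$a(\theta_X+\hat\xi,\varphi)+d(\hat u,\theta_X+\hat\xi,\varphi)=-\langle p_1,\varphi\rangle .$$
On any fixed ball this map has Lipschitz constant $o(1)$, by (5.5) and (5.12). Its values are bounded by $C+o(1)$, with $C$ independent of the ball and of $\Lambda$. This determines $R_1$, and the contraction principle gives $\mathcal Y$.

For $\tilde y=(\varphi,v)$,
$$\langle D_y\mathcal A\,\tilde y,\tilde y\rangle=\|\varphi\|^2+d(v,\theta,\varphi)+\Lambda\big[\|v\|^2+b(v,u,v)-\rho Rg(\varphi,v)\big].$$
Choose $\Lambda$ large enough to absorb $d(v,\theta,\varphi)$, and then take $L$ large. The derivative bounds follow from the implicit function theorem. ∎

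Let $f(X,\rho,p)$ be the right side of (5.13) at $y=\mathcal Y(X,\rho,p)$.

**Lemma 7.2.** *As $L\to\infty$, $f(\cdot,\cdot,0)\to F$ in $C^r(\mathcal K)$ for every $r$, uniformly in $\Pr\ge\Pr_0$.*

**Proof.** The derivatives are uniformly bounded, so uniform convergence suffices. Take any sequence $L\to\infty$, with arbitrary Prandtl numbers, along which $(X,\rho)$ converges. Let $y=\mathcal Y(X,\rho,0)$.

By (5.5) and (5.9), $u$ is within $o(1)$ of the minimizer on $V$ of
$$\tfrac12\|v\|^2-\rho R\sum_eh_e(T_{e^-}-T_{e^+})q_e(v).$$
By (5.11) and Lemma 5.3, $q(u)$ converges to the minimizer on $\mathcal Z$ of
$$\sum_e\Big(\frac{q_e^2}{2k_e}-\rho h_e(T_{e^-}-T_{e^+})q_e\Big).$$
The Euler–Lagrange equations of this problem are (5.1).

Along a subsequence, $\theta^\flat$ converges weakly in $H^1$ of the graph to a function $\vartheta$. Its values at tanks, hot vertices and cold vertices are $X_i$, $1$ and $0$. For a fixed graph function $\varphi\in E$, (5.7) and (5.8) give
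$$a(\theta,\varphi)+d(u,\theta,\varphi)\to\sum_e\int_0^1(c_e\vartheta'\varphi'+q_e\vartheta'\varphi)\,ds. \tag{7.2}$$
If $\varphi$ also vanishes at the tanks, then it is within $o(1)$ of $E_0$ by (5.11), so the limit is zero.

In particular, $c_e\vartheta''=q_e\vartheta'$ on each edge. Solving this equation gives
$$\vartheta'(0)=\beta(q_e/c_e)\big(\vartheta(1)-\vartheta(0)\big),\qquad \vartheta'(1)=\beta(-q_e/c_e)\big(\vartheta(1)-\vartheta(0)\big).$$
After integration by parts, the right side of (7.2) becomes $-\sum_i\varphi(i)F_i$, where $F_i$ is computed from the vertex values of $\vartheta$ by (5.2). Hence $F_i=0$ at the mixers. Taking $\varphi=\psi_i$ gives $f_i\to F_i$. ∎

**Proposition 7.3.** *Let $r\ge2$. For large $L$ there are $C^r$ maps $F_L$ and $Z_L$ from $[-4,4]^n\times[1,2]$ to $\mathbf R^n$ and $\mathcal H$ such that:*

*(a) $F_L\to F$ in $C^r$, uniformly in $\Pr\ge\Pr_0$;*

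*(b) the state $Z_L(X,\rho)$ has slow variables $X$, and $Z_L$ maps solutions of $X'=F_L(X,\rho)$ in the cube to strong solutions;*

*(c) every weak solution is within $O(e^{-\tau})$ in $H^1$ of one such solution, defined for all large $\tau$.*

**Proof.** Put $B=D_y\mathcal A$ and $G=-D_X\mathcal A\cdot f$, both evaluated at $y=\mathcal Y(X,\rho,p)$. Regard $\rho$ as an additional slow variable with $\rho'=0$.

Suppose that $(X,y)$ solves (5.13) and (7.1), that $y\in H^1_{loc}Y$, and that the solution stays in the range of Lemma 7.1. Then $p=\eta y'=-\mathcal A$ belongs to $L^2_{loc}Y\cap H^1_{loc}Y^*$. Differentiating $p=-\mathcal A$ gives (4.1).

Conversely, let $(X,p)$ solve (4.1), and put $y=\mathcal Y(X,\rho,p)\in H^1_{loc}Y$. Differentiating $\mathcal A=-p$ gives $B(\eta y'-p)=0$. Hence $\eta y'=p$, and (7.1) holds.

We extend the coefficients to $\mathbf R^{n+1}\times H$ by changing their arguments. Replace $(X,\rho)$ by a fixed smooth map into $\mathcal K$ that has bounded derivatives and is the identity near $[-4,4]^n\times[1,2]$. Replace $p$ by $\chi(|p|^2)p$, where $\chi$ is a fixed cutoff with small support, equal to $1$ near $0$. By Lemma 7.1, the extended system satisfies the assumptions of Section 4 uniformly in $L$ and $\Pr$.

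Lemma 4.1 gives a graph $W$, and $\|W\|_{C^r}\to0$ as $L\to\infty$. Put $F_L=f(X,\rho,W(X,\rho))$. Let $Z_L$ be the state with slow variables $X$ and fast variables $\mathcal Y(X,\rho,W(X,\rho))$. Then (a) follows from Lemma 7.2, and (b) follows from the converse above.

By Proposition 6.1, every weak solution eventually satisfies $X\in[-3,3]^n$, $\|y\|\le R_0$ and
$$|p|^2=\eta\big(m(\xi',\xi')+\Lambda m_1(u',u')\big)\le CL^{-2}.$$
It therefore solves the extended system. The solution on the graph that tracks it eventually stays in $[-4,4]^n$. Since $\mathcal Y$ is Lipschitz, (c) follows. ∎

## 8. Control of the network field

Let $\sigma(s)=1/(1+e^{-s})$.

**Lemma 8.1.** *Let $Q$ and $\delta$ be as in Theorem 3.2. There is a family*
$$\mathcal N(x,\rho)=-(x+x_*)+\sum_{j=1}^M\omega_j\,\sigma\big(\rho(A_j\cdot x+b_j)\big)$$
*with $\|\mathcal N-Q\|_{C^r(\mathcal B^n\times[1,2])}<\delta$ and $x\cdot\mathcal N<0$ for all $|x|\ge1$. The components $\omega_{ji}$ of the vectors $\omega_j$ are positive, $\sum A_j=0$ and $\sum b_j=0$.*

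**Proof.** We first show that the constants and the functions $\sigma(\rho(A\cdot x+b))$ span a dense subspace of $C^r([-3,3]^n\times[1,2])$. In the coordinates $\zeta=(\rho x,\rho)$ these functions are $\sigma(\ell\cdot\zeta)$, with $\ell\in\mathbf R^{n+1}$ arbitrary. As in [11], differentiate $\sigma(s\,\ell\cdot\zeta)$ at $s=0$. All odd Taylor coefficients of $\sigma$ are nonzero, so the closed span contains $(\ell\cdot\zeta)^k$ for odd $k$. Hence it contains all odd polynomials and all odd smooth functions. Our compact set lies in the half-space $\zeta_{n+1}>0$, so every smooth function on it has an odd extension. This proves density.

We may assume that $Q$ is smooth and is extended to $\mathbf R^n$ with $x\cdot Q<0$ for $|x|\ge1$. Approximate $Q+x$ on the cube by a finite combination $\mathcal N_1$. Then $-x+\mathcal N_1$ has the required accuracy and sign in the cube, and $|\mathcal N_1|\le C_1$ everywhere.

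Add to its $i$-th component the term
$$-C_2\big[\sigma(\rho s(x_i-2))-\sigma(\rho s(-x_i-2))\big],\qquad C_2>2\sqrt n\,C_1 .$$
This term has the sign of $-x_i$. As $s\to\infty$, it tends to zero in $C^r$ on the unit ball, and its modulus exceeds $C_2/2$ for $|x_i|\ge3$. For large $s$ the sign condition therefore holds outside the cube as well.

Finally, write each coefficient vector as $\omega^+-\omega^-$ with positive components, and use $-\sigma(s)=\sigma(-s)-1$. The parameters $(A_j,b_j)$ then occur in opposite pairs. The constant terms are collected in $x_*$. ∎

**Proposition 8.2.** *There are a buildable network, a point $X_*$ and a number $\gamma>0$, with $X_*+\gamma\mathcal B^n\subset(-1,1)^n$, such that $F^*(x,\rho)=\gamma^{-1}F(X_*+\gamma x,\rho)$ satisfies*
$$
\begin{gathered}
\|F^*-Q\|_{C^r(\mathcal B^n\times[1,2])}<\delta,\\
x\cdot F^*<0\quad\text{if }|x|\ge1\text{ and }X_*+\gamma x\in[-4,4]^n.
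\end{gathered} \tag{8.1}
$$

**Proof.** Take $\mathcal N$ from Lemma 8.1 and a small $\mu>0$. Put $\gamma=\mu^2$, $X_*=\mu^2x_*$ and $\bar x=x+x_*$, so that $X=\mu^2\bar x$.

Use tanks $1,\dots,n$, one hot vertex $0$, cold vertices $\mathsf c_1,\dots,\mathsf c_M$ and mixers $\mathsf m_1,\dots,\mathsf m_M$. The edges are as follows.

| Edge | $c_e$ | $k_e$ | $h_e$ |
|---|---|---|---|
| $i\to\mathsf c_j$, $0\le i\le n$ | $1/M$ | $k$ | $h_{ij}$ |
| $0\to\mathsf m_j$ and $\mathsf m_j\to\mathsf c_j$ | $\mu$ | $k$ | $0$ |
| $\mathsf m_j\to i$, $1\le i\le n$ | $\mu^2\omega_{ji}$ | $0$ | $0$ |

The heights are defined by
$$kh_{ij}=-(2n+3)\mu^{-1}A_{ji}\quad(i\ge1),\qquad kh_{0j}=-(2n+3)\mu\,(b_j-A_j\cdot x_*),$$
with $k$ so large that $|h_{ij}|<\frac14$.

Put $s_j=\rho(A_j\cdot x+b_j)$. Take the pressure $0$ at the vertices $0,\dots,n$, the pressure $-\mu s_j/k$ at $\mathsf m_j$, and the pressure $-2\mu s_j/k$ at $\mathsf c_j$. The flux along $0\to\mathsf m_j\to\mathsf c_j$ is then $\mu s_j$. The flux along $i\to\mathsf c_j$ is
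$$q_{ij}=2\mu s_j+k\rho h_{ij}T_i .$$
Since $k\rho\sum_{i=0}^nh_{ij}T_i=-(2n+3)\mu s_j$, the fluxes balance at $\mathsf c_j$. They balance at $0,\dots,n$ because $\sum_js_j=0$ and $\sum_jh_{ij}=0$. So these fluxes solve (5.1). For a tank,
$$q_{ij}=\mu\big(2s_j-(2n+3)\rho A_{ji}\bar x_i\big).$$

Formula (5.2) gives the temperatures of the mixers,
$$T_{\mathsf m_j}=\frac{\beta(-s_j)+\mu\sum_i\omega_{ji}X_i}{\beta(s_j)+\beta(-s_j)+\mu\sum_i\omega_{ji}},$$
and the field
$$F_i^*=-\lambda_i\bar x_i+\sum_j\omega_{ji}(T_{\mathsf m_j}-X_i),\qquad \lambda_i=\frac1M\sum_j\beta(Mq_{ij}).$$
Since $\beta(s)=e^{-s}\beta(-s)$, we have $T_{\mathsf m_j}\to\sigma(s_j)$ as $\mu\to0$. Hence $F^*\to\mathcal N$ in $C^r$ on bounded sets of $x$.

It remains to consider large $x$ with $X\in[-4,4]^n$. There $|T_{\mathsf m_j}|\le4$. The inequalities $1-s/2\le\beta(s)\le1+|s|$ and the identity $\sum_jq_{ij}=0$ give
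$$1\le\lambda_i\le1+C\mu(1+|\bar x|).$$
Therefore, with $C$ independent of $\mu$,
$$x\cdot F^*\le-(1-C\mu)|\bar x|^2+C(1+|\bar x|).$$
This is negative outside a ball independent of $\mu$. So (8.1) holds for a small $\mu$, which we now fix.

The conditions (8.1) are strict inequalities on compact sets. They survive small changes of the $k_e$, so we may assume that all $k_e$ are positive. Choose any distinct points $o_i$ with no three collinear. For large $R$, replace each edge by
$$N_e=\lceil RJl_ec_e^2/k_e\rceil$$
parallel edges of the same height, with conductances $c_e/N_e$ and $RJl_e(c_e/N_e)^2$. The new network is buildable. The parallel edges carry equal fluxes, so they act as one edge with conductances $c_e$ and $RJl_ec_e^2/N_e$. The latter tends to $k_e$ as $R\to\infty$. Thus (8.1) holds for large $R$. ∎

## 9. Proof of main results

**Proof of Theorem 3.2.** Take the network from Proposition 8.2 and build the vessel with a large $L$. With the maps of Proposition 7.3, put
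$$\tilde Q(x,\rho)=\gamma^{-1}F_L(X_*+\gamma x,\rho),\qquad Z(x)=Z_L(X_*+\gamma x,\rho).$$
By part (a), $\tilde Q$ satisfies (8.1) for all $\Pr\ge\Pr_0$. By part (b), $Z$ is an embedding and Definition 3.1(i) holds. By the sign condition in (8.1), a trajectory that stays in the cube enters $\mathcal B^n$ in finite time and remains there. So part (c) gives Definition 3.1(ii). ∎

**Proof of Theorem 3.3.** *Step 1: a field with one attractor.* Plykin [14] constructed a diffeomorphism of $S^2$, which we may take orientation preserving, whose chain recurrent set consists of a hyperbolic strange attractor and finitely many hyperbolic sources. Its suspension is a flow on $\Sigma=S^2\times S^1\subset\mathbf R^3\times\mathbf R^2$.

On the ball of radius $2$ consider
$$\mathcal V(x',x'')=(|x'|^2-1)^2+(|x''|^2-1)^2 .$$
The field $-\nabla\mathcal V$ is inward. At each critical point outside $\Sigma$ the Hessian has a negative eigenvalue. Perturb $\mathcal V$ slightly, away from $\Sigma$, so that these critical points become nondegenerate.

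Let $Q=-\nabla\mathcal V+Q_1$, where $Q_1$ extends the suspension field, is supported near $\Sigma$, and preserves $|x'|$ and $|x''|$. Then $\mathcal V$ is a Lyapunov function, and the directions normal to $\Sigma$ contract. The chain recurrent set of $Q$ is therefore hyperbolic, and its only attracting basic set is the suspended Plykin attractor. By the $\Omega$-stability theorem [6], these properties and the orbital type of the attractor persist under $C^1$ small perturbations.

Rescale the ball, and apply Theorem 3.2 to this constant family with $r=2$ and small $\delta$. For a $C^2$ Axiom A flow, Lebesgue almost every point lies in the basin of an attractor and is generic for its Sinai–Ruelle–Bowen measure [2]. That measure is ergodic, and has positive entropy when the attractor has an unstable direction. Let $\mathfrak A$ and $\mathfrak m$ be the images under $Z$ of the attractor of $\tilde Q$ and its measure.

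Every steady or periodic solution lies on $\mathcal M$, where it is hyperbolic and is not a sink. This proves (iii).

*Step 2: the phase map.* Steps 1 and 2 of Proposition 6.1 show that a strong solution is global once $|\theta|\le2$ and $\|\nabla u\|_2\le L^4$ hold at the same time. This gives the stated data in $\mathcal R$. Together with continuous dependence and Proposition 6.1, it also shows that $\mathcal R$ is open.

Let $\mathcal S_\tau$ be the semiflow on $\mathcal H$. For an initial state $\mathbf z$ near $\mathcal M$, let $\Theta(\mathbf z)$ be the $X$-component of $\Pi(X(1),\rho,\eta y'(1))$. This is a $C^1$ map. On $\mathcal M$ it is the time one map of $F_L$. Hence $D\Theta$ is surjective in a neighbourhood of $\mathcal M$.

Fix $\mathbf z_0\in\mathcal R$ and a large $T$. For $\mathbf z$ near $\mathbf z_0$ in $\mathcal X$, the state $\mathcal S_T\mathbf z$ is close to $\mathcal M$ and has $|\theta|\le2$. By the maximum principle and (4.2), after time $T+1$ the solution stays where the cutoffs of Section 7 are inactive. So it is tracked by the trajectory of $F_L$ passing through $\Theta(\mathcal S_T\mathbf z)$ at time $T+1$. This point lies in the interior of $X_*+\gamma\mathcal B^n$.

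*Step 3: the phase map is a submersion.* It suffices to show that $D\mathcal S_T(\mathbf z_0)$ has dense range in $V\times E$. In a three dimensional Lipschitz domain the Stokes operator satisfies [3]
$$\|u\|_\infty^2\le C(\Omega)\|\nabla u\|_2\|Au\|_2 .$$
The usual enstrophy estimate then gives $u\in L^2(0,T;L^\infty)$ for a strong solution.

Consider the adjoint of the linearized system, with unknowns $(v,\varphi)$. Modulo gradients, its lower order terms are multiples of $u\cdot\nabla v$, $(\nabla v)^{\mathsf T}u$, $\theta\nabla\varphi$, $u\cdot\nabla\varphi$ and $v_3$. Their $L^2$ norms are at most $k(\tau)\|(v,\varphi)\|_{H^1}$ with $k\in L^2(0,T)$. Under this condition, a parabolic equation with self-adjoint principal part has backward uniqueness, by the Bardos–Tartar lemma [21, §III.6].

Consequently, the linearized evolution from $0$ to any $T'\in(0,T)$ has dense range in $L^2$. The evolution from $T'$ to $T$ maps $L^2$ continuously into $V\times E$, and tends strongly to the identity of $V\times E$ as $T'\to T$. This proves the required density.

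*Step 4: typical data.* We have shown that $\Theta\circ\mathcal S_T$ is a $C^1$ submersion near $\mathbf z_0$. The basin of the attractor is open and dense in the ball. Its preimage under this continuous open map is open and dense, which proves (i).

The Cameron–Martin space of a nondegenerate Gaussian measure is dense. Choose in it an $n$-dimensional subspace on which the derivative of $\Theta\circ\mathcal S_T$ is invertible near $\mathbf z_0$. The conditional measures on the translates of this subspace are absolutely continuous [8]. By Fubini's theorem, the preimage of a Lebesgue null set is null near $\mathbf z_0$. Countably many such neighbourhoods cover $\mathcal R$. A solution has the same time averages as the trajectory that tracks it, so (ii) follows. ∎

**Proof of Corollary 3.4.** For (a), embed the manifold in a ball and extend the field to an inward field that contracts the normal directions. The given set remains hyperbolic, and hyperbolic sets persist under $C^1$ small perturbations [6]. Approximate the field by a smooth one and apply Theorem 3.2.

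For (b), the Lorenz field is inward on a large ball centred at $(0,0,38)$. It has a transitive singular hyperbolic attractor that persists under small perturbations of the field [23, 1]. Rescale the ball and apply Theorem 3.2.

Part (c) is immediate, since the approximation is joint in $(x,\rho)$. ∎

## 10. Conclusion

Uniform gravity and a constant temperature difference suffice to produce every robust type of finite dimensional dissipative dynamics, and every robust route to chaos. The prescribed dynamics governs all weak solutions. In some vessels the Ruelle–Takens picture holds for almost every regular initial state.

The vessels are special: they are wide, they contain many thin tubes, and the Rayleigh number is very large. The inertia of the fluid is negligible in them, and the chaos comes from the advection of heat. Our results do not decide what happens in a rectangular box or a flat layer. They also do not cover two dimensions, because the network of Section 8 is not planar.
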